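\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\p}{\mathfrak{p}}
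\newcommand{\e}{\varepsilon}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lie}{\operatorname{Lie}}

\title{The multi-monopole wall is not of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The count of two-spinor Seiberg--Witten monopoles on a 3-manifold can jump when the metric and auxiliary connection meet a wall, on which $\Z/2$-harmonic spinors appear. This wall has been conjectured to have codimension one. We prove that on every closed oriented 3-manifold, it contains a translate of every sufficiently small compact set of smooth parameters. It is therefore not Haar null, and it cannot be covered by countably many hypersurfaces. The proof inserts a sequence of thin branch circles into a spinor which almost vanishes along a curve, choosing them so as to cancel the obstruction to solving the Dirac equation.
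\end{abstract}

\maketitle

\section{Introduction}

This article concerns the size of the set of parameters at which compactness fails for the Seiberg--Witten equations with two spinors. We first recall the expected picture, then state our result and describe the mechanism behind it.

\subsection{Multi-monopoles and the wall}

Let $Y$ be a closed, connected, oriented 3-manifold and let $E\to Y$ be the trivial $\mathrm{SU}(2)$-bundle. Write $\PP_Y$ for the space of pairs $\p=(g,B)$ of a metric on $Y$ and a connection on $E$, with the $C^\infty$ topology. It is an open subset of an affine Fr\'echet space. Given a spin$^c$ structure $\mathfrak{s}$, a \emph{multi-monopole} is a solution of the Seiberg--Witten equations in which the spinor is twisted by $(E,B)$.

We define the \emph{wall} $\W_Y\subset\PP_Y$ to be the set of $\p$ for which there are parameters $\p_i\to\p$ carrying multi-monopoles whose spinors have $L^2$ norms tending to infinity. This closed set is where the moduli spaces fail to form a proper family, so that solutions can be gained or lost as $\p$ varies. Haydys and Walpuski \cite{HW} proved that $\W_Y$ lies in the set $\ZZ_Y$ of parameters admitting a \emph{$\Z/2$-harmonic spinor}. This is a non-zero, H\"older continuous, two-valued $W^{1,2}$ solution $\pm\Psi$ of the real Dirac equation $D_\p\Psi=0$ \cite{Tau,LPZ}. The following expectation underlies the study of wall-crossing; see \cite[Conjecture 1]{Wil} and \cite[\S1.5]{Par2}.

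\begin{conj}\label{conj}
The sets $\W_Y$ and $\ZZ_Y$ have codimension one in $\PP_Y$.
\end{conj}

There is a good deal of evidence for this. Doan and Walpuski \cite{DW} analysed the walls caused by nowhere vanishing harmonic spinors. Takahashi \cite{Tak} and Parker \cite{Par1} developed the deformation theory of spinors branched along a smooth link, and Parker showed that the regular, unobstructed ones occur along hypersurfaces, which belong to the wall \cite{Par2}. The remaining spinors were expected to form strata of higher codimension. On the product of a circle and a Riemann surface, Doan \cite{Doa} proved compactness for generic product parameters, and Wilson \cite{Wil} described the exceptional ones in terms of wobbly bundles.

\subsection{Translating compact sets into the wall}

From now on, $\mathfrak{s}$ is induced by a spin structure. Our main result shows that the wall is much larger than Conjecture \ref{conj} predicts.

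\begin{theorem}\label{main}
For every $Y$ there is a non-empty open set $\mathcal U\subset\PP_Y$ with the following property. For every compact set $K\subset\mathcal U$, there is a smooth $\beta\in\Omega^1(Y;\mathfrak{su}(2))$ such that
$$(g,B+\beta)\in\W_Y\subset\ZZ_Y\qquad\text{for all }(g,B)\in K.$$
\end{theorem}

By a \emph{hypersurface} we mean a set which is locally the zero set of a $C^1$ function with non-vanishing differential. Any submanifold of positive codimension, finite or infinite, is locally contained in one. A Borel set is \emph{Haar null} if some Borel probability measure vanishes on all of its translates. This is the usual substitute for measure zero in infinite dimensions \cite{Chr,HSY}.

\begin{cor}\label{cor}
The following statements hold for $\W_Y$, and hence for $\ZZ_Y$.
\begin{enumerate}
\item Let $\mathcal B$ be any Banach space continuously included in the space of smooth perturbations of $(g,B)$. Then for some $\p_0\in\PP_Y$, the wall contains an open ball of $\p_0+\mathcal B$.
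\item The wall is not contained in a countable union of hypersurfaces.
\item The wall is not Haar null.
\end{enumerate}
\end{cor}

\begin{proof}
Bounded sets in $C^\infty$ are precompact, so Theorem \ref{main} applies to the closure of a small ball of $\mathcal B$ centred at a point of $\mathcal U$. This gives (1). For (2), take $\mathcal B$ dense in the smooth perturbations. A non-zero differential cannot vanish on $\mathcal B$, so each hypersurface meets the ball in a meagre set, and Baire's theorem applies. For (3), every Borel probability measure gives positive mass to a compact subset of some translate of $\mathcal U$.
\end{proof}

Thus Conjecture \ref{conj} fails whether codimension one is understood through submanifolds or through measure. Part (1) applies to any finite-dimensional space of perturbations, and to the spaces of smooth perturbations which Floer \cite{Flo} introduced in order to use the Sard--Smale theorem.

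\begin{remark}
We do not decide whether the wall is nowhere dense in the $C^\infty$ topology. The form $\beta$ depends on $K$, and it is chosen to be rougher than every element of $K$. Note also that $\W_Y$ records non-compactness as the parameter varies, which is the notion relevant to wall-crossing. We make no claim about the moduli space at one fixed parameter.
\end{remark}

\subsection{Cancelling the obstruction with branch circles}

We start from a single-valued harmonic spinor which vanishes along a circle. After the parameter is perturbed, there is one real obstruction $\lambda$ to solving the Dirac equation, and the spinor has a small \emph{residual} along a nearby curve. Wherever the residual has a suitable shape, a thin branch circle can be inserted. This insertion is optional, and it changes both $\lambda$ and the residual elsewhere by computable amounts.

The form $\beta$ creates sites for such circles in infinitely many generations, accumulating at a point of the curve. The sites are the same for all $\p\in K$, but we may choose which ones to use. In each generation we make a choice which nearly cancels $\lambda$, together with many Taylor coefficients of the residual at the accumulation point. The second cancellation keeps the sites of the next generation usable. In the limit, $\lambda=0$.

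Our model for a branch circle is the two-valued harmonic function of Donaldson \cite{Don2} and Yan \cite{Yan1}, which branches along an ellipse. Yan \cite{Yan2} glued it into non-degenerate zeros of harmonic 1-forms. Here the width $\e$ of the ellipse must tend to zero faster than any power of the scale of the site, so we need a deformation theory whose constants grow more slowly than any power of $1/\e$. This is developed in Sections \ref{sec:model} and \ref{sec:def}. As in \cite{Tak,Don1,Par1}, singular terms are removed by moving the branch curve; see \cite{IFT} for another treatment which avoids the Nash--Moser theorem. Section \ref{sec:ind} contains the induction, and Section \ref{sec:end} passes to multi-monopoles using \cite{LPZ,Par2}.

Wild branch sets for specially chosen smooth metrics were found by Chen and He \cite{CH}. The idea that infinitely many discrete choices can fill an interval of critical values goes back to Kupka's counterexample to Sard's theorem \cite{Kup}, and its robustness here is analogous to that of the blenders of Bonatti and D\'iaz \cite{BD}.

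\section{Spinors branched along a thin ellipse}\label{sec:model}

In this section we rewrite the Dirac equation in terms of differential forms and describe the model solution, keeping track of the dependence on its width.

\subsection{Spinors as differential forms}

Let $S$ be the spinor bundle. The operator $D_\p$ acts on the real rank $4$ bundle $\mathrm{Re}(S\otimes E)$. An isomorphism $E\simeq S$, which we call a \emph{gauge}, identifies this bundle with $\Lambda^0\oplus\Lambda^1$. In an orthonormal frame we write $(h,\omega)=h+\omega_1\qi+\omega_2\qj+\omega_3\qk\in\HH$. Clifford multiplication acts on the left, changes of gauge act on the right, and
$$D_\p=D_g+V,\qquad D_g(h,\omega)=(d^*\omega,\ dh+*d\omega),$$
with $V$ symmetric. We write $D$ for the operator of the Euclidean metric $g_0$. Adding $\beta=\sum\beta_ldx_l$ to $B$ adds the term $c(\beta)\psi=\sum dx_l\cdot\psi\,\beta_l$, where $\beta_l\in\operatorname{Im}\HH$. The map $c$ is an isomorphism onto the trace-free symmetric endomorphisms.

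The boundary term in Green's formula for $D_g+V$ is the skew form
\begin{equation}\label{flux}
\varpi(\psi,\psi')=\int_\Sigma h*\omega'-h'*\omega+\omega\wedge\omega'.
\end{equation}
For two solutions it depends only on the homology class of the closed surface $\Sigma$. It vanishes if both solutions extend over the inside of $\Sigma$. This remains true if they are branched along a $C^1$ curve near which $|\psi||\psi'|$ is bounded. On $\R^3$ it also vanishes if both extend over the outside and are $O(|x|^{-2})$.

A \emph{twisted} form is an odd form on a double cover branched along a link. For a smooth link this cover is a Lipschitz Riemannian manifold, so the $L^2$ Poincar\'e lemma, Rellich's lemma and Hodge theory are available \cite{Tel}. A twisted spinor has \emph{finite energy} if $h,dh,\omega\in L^2_{loc}$. Curves have zero capacity, so the equations such a spinor satisfies off the link hold weakly across it. If $u$ is a twisted harmonic function in $W^{1,2}$, then $|u|$ is subharmonic.

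\begin{lemma}\label{perturb}
Let $\Psi$ be a spinor, possibly twisted.
\begin{enumerate}
\item Any spinor supported where $\Psi\neq0$ is of the form $c(\beta)\Psi$, where $\beta$ is a smooth pointwise function of the data and has the same support.
\item Suppose $\Psi\neq0$ lies in the kernel of a self-adjoint realisation of $D_\p$ with compact resolvent. Then there are arbitrarily small $\beta$, supported in any given open set, for which the kernel of $D_\p+c(\beta)$ is $\R\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A trace-free symmetric matrix can send a non-zero vector to any other, which gives (1). For (2), let $\phi\notin\R\Psi$ be in the kernel. If $\phi=u\Psi$ on an open set then $du\cdot\Psi=0$, contradicting unique continuation. So $\phi$ and $\Psi$ are independent somewhere in the given set, and we can choose $\beta$ with $c(\beta)\Psi=0$ and $\int\langle c(\beta)\phi,\phi\rangle\neq0$. A small multiple of $\beta$ lowers the dimension of the kernel. Now repeat.
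\end{proof}

\subsection{Ellipsoidal coordinates}

Let $\e>0$ be small. Until the end of Section \ref{sec:def}, the constants in $C$, $O$, $\lesssim$ and $\simeq$ are independent of $\e$. The letter $\Lambda$ denotes a function of $\e$ which is $O(\e^{-\nu})$ for every $\nu>0$, and it may increase from line to line. We write $\BB_r$ for the ball of radius $r$ about $0$, and $z=(x_2,x_3)$.

For $(s,n)\in\R\times S^2$, put $\sigma=\sqrt{\e^2+s^2}$ and $w=\sigma\sqrt{1+s^2}$. The map
$$\pi(s,n)=\big(\sqrt{1+s^2}\,n_1,\ \sigma n_2,\ sn_3\big)$$
is the double cover of $\R^3$ branched along the ellipse $\Gamma=\{x_1^2+x_2^2/\e^2=1,\ x_3=0\}$. Its involution changes the signs of $s$ and $n_3$. Off the disc $\{s=0\}$, we identify twisted forms with ordinary ones using the sheet $s>0$. The points $\pm e_1$ are the \emph{tips} of $\Gamma$. For $|s|\le10$, define
$$\tau=\sigma^2+n_2^2+n_3^2,\qquad\rho=\sigma\sqrt\tau,\qquad\delta=\dist(\cdot,\Gamma)/\rho,$$
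and $\tilde g=\tau\,ds^2+dn_1^2+\sigma^2(dn_2^2+dn_3^2)$. The next lemma says that $\rho$ is the natural length scale.

\begin{lemma}\label{geometry}
The following hold for $|s|\le10$.
\begin{enumerate}
\item $\e^2+|z|\lesssim\rho\le\tau$ and $\tau\simeq\e^2+\dist(x,\{\pm e_1\})$.
\item For a small constant $c_0$, the functions $\rho,\tau$ vary by bounded factors on each ball $\BB(x,10c_0\rho(x))$. After this ball is rescaled to unit size, its intersection with $\Gamma$ lies in one arc with uniformly bounded derivatives of each order.
\item $\delta\simeq s^2/\sigma^2+n_3^2/\tau$, and the singular values of $d\pi$ with respect to $\tilde g$ are comparable to $1,\delta^{1/2},\delta^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m^2=n_2^2+n_3^2$. For $\e=0$ the distance to the nearer tip is $\sqrt{1+s^2}-|n_1|\simeq s^2+m^2$, and restoring $\e$ moves the point by at most $\e m$. The rest of (1) is immediate.

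The other claims are clear where $\sigma\geq1/2$. Around any other point, with $\sigma,\rho$ frozen at their central values, use the chart $(s,n_2,n_3)/\sigma$ if $m\le\sigma$, and $(s/\sigma,\ n_1/\rho,\ \arg(n_2+in_3))$ otherwise. On a ball of fixed size in this chart, $\sigma$ and $\tau$ vary by bounded factors, $\rho^{-2}\tilde g$ is uniformly Euclidean, and $\pi/\rho$ has bounded derivatives of each positive order. If $dn$ is the round area form, then
$$\pi^*\mathrm{vol}=w\Big(\frac{s^2n_1^2}{1+s^2}+\frac{s^2n_2^2}{\sigma^2}+n_3^2\Big)ds\,dn.$$
So the Jacobian in the chart is comparable to $s^2/\sigma^2+n_3^2/\tau$. Near the ramification circle $\{s=n_3=0\}$, this is comparable to the squared distance from it. Along that circle $d\pi$ has rank one and is isometric in the tangent direction. The transverse quadratic part of $\pi$ thus has uniformly definite Jacobian, so it is uniformly non-zero on unit vectors and has degree two. Since $\pi$ is globally two-to-one, the chart and its mirror image contain the whole preimage of a ball of radius comparable to $\rho$. This gives (2) and (3).
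\end{proof}

\subsection{The model solution}

Define odd functions of $s$ by
$$U=\int_0^s\frac{ds}{w},\qquad U_1=\int_0^s\frac{ds}{(1+s^2)w},\qquad U_2=\int_0^s\frac{ds}{\sigma^2w},\qquad U_3=-\frac1{sw}-U_1-U_2,$$
so that $U_3'=1/(s^2w)$. The function of Donaldson and Yan is $f=\frac12(\sum U_lx_l^2-U)$. Differentiating the equation of the ellipsoid $\{s=\mathrm{const}\}$ shows that
$$\Psi_0:=df=\sum U_lx_l\,dx_l,\qquad d^*\Psi_0=0,$$
and that $*dU$ restricts to $dn$ on each ellipsoid. The functions $U=x\cdot\nabla f-2f$ and $\partial_1f=x_1U_1$ are therefore twisted and harmonic as well. Put
$$\psi_0=\sum U_l(\infty)x_l\,dx_l,\qquad\phi_0=\Psi_0-\psi_0,\qquad L=U_1(\infty).$$
Then $L\simeq\log(1/\e)$ and $U_2(\infty)\simeq\e^{-2}$. For $|s|\le3\e$, the components of $\Psi_0$ are comparable to $sn_1/\e$, $sn_2/\e^2$ and $-n_3/\e$. For $s\geq\e$, those of $\phi_0$ are given by the tails of the integrals. We obtain
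\begin{equation}\label{modelbounds}
|\Psi_0|\simeq\delta^{1/2}\tau/\rho\quad(|s|\le3\e),\qquad|\phi_0|\lesssim L\tau/\rho\quad(\e\le s\le10),
\end{equation}
and $\phi_0=-x/(3|x|^3)+O(|x|^{-3})$ for $|x|\geq2$. Interior estimates give the corresponding bounds on derivatives.

We also need the single-valued solution
$$\psi_2=\big(x_1^2-x_3^2-\tfrac13,\ 2x_1x_3\,dx_2\big)$$
of $D\psi_2=0$. On $\{s=0\}$, the 1-form $\Psi_0$ pulls back to zero and $*\Psi_0$ pulls back to $-n_3^2\,dn$. Shrinking $\Sigma$ to this surface in \eqref{flux} gives
\begin{equation}\label{pairings}
\varpi(\psi_2,dU)=\int_{S^2}(n_1^2-\tfrac13)\,dn=0,\qquad\varpi(\phi_0,\psi_2)=\int_{S^2}(n_1^2-\tfrac13)n_3^2\,dn=-\frac{8\pi}{45}.
\end{equation}
The first identity will fix the length of a branch circle, and the second its effect on the obstruction.

\section{Deformation theory of the thin ellipse}\label{sec:def}

We now show that a branch circle can be inserted into any solution sufficiently close to $\psi_0+\eta\psi_2$, for small $\eta\neq0$. The function and 1-form parts of a spinor are given different weights. This is compatible with moving the branch curve because $d\omega$ does not involve the metric.

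\subsection{Function spaces}

Let $|u|_k(x)$ be the scale-invariant $C^{k,1/4}$ norm of $u$ on the ball about $x$ of radius $\frac12\dist(x,\Gamma)$. We define Banach spaces by describing their unit balls, up to equivalence. The space $\Y$ consists of twisted spinors $(G_0,G)$ with
$$|G_0|_0\le\delta^{-1/4}\tau/\rho^2,\qquad|G|_0\le\delta^{-1/4}/\rho.$$
The space $\X$ consists of twisted spinors $\xi=(h,\omega)$ with
$$|h|_1\le\delta^{1/2},\qquad|\omega|_1\le\delta^{1/2}\tau/\rho,\qquad\|D\xi\|_\Y\le1.$$
Outside $\BB_5$, the weights are replaced by $|x|^{-4}$ for $\Y$ and by $|x|^{-2}$ for $\X$. Finally, $\V$ consists of vector fields $v$ on $\R^3$, supported in $\{|s|\le\e/2\}$, such that
\begin{equation}\label{vnorm}
|v|\le\rho,\qquad|\nabla v|\le1,\qquad|\nabla^2v|_0\le\delta^{-3/4}/\rho,
\end{equation}
and $\Lie_vg_0$ is a multiple of $g_0$ along $\Gamma$.

By Whitney's extension theorem, a vector field along $\Gamma$ and a normal derivative, bounded at scale $\rho$ in $C^{1,1/4}$ and $C^{1/4}$ respectively, extend linearly to a field satisfying \eqref{vnorm} up to a constant. The normal derivative can be used to prescribe the trace-free part of $\Lie_vg_0$ along $\Gamma$ arbitrarily. In particular, every such field along $\Gamma$ has an extension in $\V$.

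By naturality, $-D\Lie_v\Psi_0$ is the derivative of $D_g\Psi_0$ in the direction $\dot g=\Lie_vg_0$. It has only a function component. For $v$ in the unit ball of $\V$, the variation of the Hodge star on 1-forms is scalar up to $O(\delta^{1/4})$, and has gradient $O(\delta^{-3/4}/\rho)$. So \eqref{modelbounds} shows that $D\Lie_v\Psi_0$ is bounded in $\Y$.

\subsection{Regularity along the branch curve}

Write $\|u\|_{y,r}$ for the root mean square of $u$ over $\BB(y,r)$, and $[u](x)=\|u\|_{x,c_0\rho(x)}$. The following lemma, proved by the usual Campanato iteration, identifies the singular part of a finite energy solution with a displacement of $\Gamma$.

\begin{lemma}\label{edge}
Rescale a ball centred on $\Gamma$, of radius at most $c_0\rho$, to $\BB_1$, and normalise $\Psi_0$ so that $|\Psi_0|\simeq\dist(\cdot,\Gamma)^{1/2}$. Suppose $\phi$ has finite energy, $\|\phi\|_{L^2}\le1$ and $|D\phi|\le\dist(\cdot,\Gamma)^{-1/4}$. Then there is a unique normal field $\gamma$ along $\Gamma\cap\BB_{1/2}$ with
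$$\|\phi-\partial_{\gamma(y)}\Psi_0\|_{y,r}\le Cr^{1/2}\qquad(y\in\Gamma\cap\BB_{1/2},\ r\le1/4).$$
Moreover, $\|\gamma\|_{C^{1,1/4}}\le C$.
\end{lemma}

\begin{proof}
First consider finite energy solutions of $D(h,\omega)=0$ branched along the line $\zeta=0$ in $\R_t\times\C_\zeta$. By separation of variables, twisted harmonic functions expand in homogeneous terms of degrees $\frac12,\frac32,\dots$. If $h_k$ is the degree $k$ term of $h$, then $(h_k,\ x\times\nabla h_k/(k+1))$ is a solution. After these are subtracted, $\omega$ is the differential of a twisted harmonic function. So every solution is, up to a remainder with root mean square $O(r^{3/2})$ on $\BB_r$, of the form
\begin{equation}\label{eight}
d\operatorname{Re}\big((c_1+c_2t)\zeta^{1/2}\big)+\big(d\operatorname{Re}\zeta^{3/2}\big)q,\qquad c_1,c_2\in\C,\quad q\in\HH.
\end{equation}
In particular, every blow-up of $\Psi_0$ along $\Gamma$ is $d\operatorname{Re}(c\zeta^{3/2})$ with $|c|\simeq1$.

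For $y\in\Gamma$, let $\mathcal J_y$ be the space of exact solutions $\Lie_k\Psi_0+\Psi_0q$. Here $q\in\HH$, and $k(x)=e+e'\times(x-y)$ is a Killing field with $e,e'$ normal to $\Gamma$ at $y$. Under blow-up, $\mathcal J_y$ converges to the space \eqref{eight}. Hence for small $r$ the norm $\|\cdot\|_{y,r}$ on $\mathcal J_y$ is comparable to $r^{-1/2}|e|+r^{1/2}(|e'|+|q|)$. We claim that for a small fixed $\vartheta$ and all sufficiently small $r$,
$$\inf_{J\in\mathcal J_y}\|\phi-J\|_{y,\vartheta r}\le\vartheta\|\phi\|_{y,r}+Cr\|D\phi\|_{y,r}.$$
Otherwise, rescale a sequence of counterexamples to have unit norm on $\BB_1$, with $D\phi=(G_0,G)\to0$ in $L^2$ and $\Gamma$ tending to a line. Since $\Delta h=d^*G$, Caccioppoli's inequality bounds $dh$, and then $d\omega$ and $d^*\omega$, locally in $L^2$. A subsequence converges in $L^2_{loc}$ to a solution of the model problem. This contradicts the $O(r^{3/2})$ remainder above.

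Iterating the claim gives a bounded $J_y\in\mathcal J_y$ with $\|\phi-J_y\|_{y,r}\le Cr^{3/4}$. Let $k_y$ be its Killing field and put $\gamma(y)=k_y(y)$. This is the only normal vector with $\|\phi-\partial_{\gamma(y)}\Psi_0\|_{y,r}=o(r^{-1/2})$. For $y'\in\Gamma$ at distance $r$ from $y$, apply the bound just proved to $\phi-J_y$ on $\BB(y,4r)$. It shows that $\gamma(y')$ differs from the normal part of $k_y(y')$ by $O(r^{5/4})$. This is the required $C^{1,1/4}$ bound.
\end{proof}

\subsection{The linearised equation}

Let $\chi$ be a smooth odd function of $s/\e$, equal to $0$ for $|s|\le\e$ and to $1$ for $s\geq2\e$. It turns ordinary spinors into twisted ones. Define
$$\LL:\X\oplus\V\oplus\R^2\to\Y,\qquad\LL(\xi,v,a,b)=D\big(\xi-\Lie_v\Psi_0+\chi\,(b,\,a\,dx_1)\big).$$

\begin{prop}\label{linear}
The operator $\LL$ has a right inverse $\LL^{-1}$ of norm at most $\Lambda$, and $\LL^{-1}D(\chi\psi_2)$ has $b=0$.
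\end{prop}

\begin{proof}
Let $(G_0,G)$ have unit norm. A part supported outside $\BB_2$ can be solved away using the Euclidean fundamental solution of $D$, multiplied by $\chi$. So we may assume the support is in $\BB_3$. For a solution $\psi$ of $D\psi=0$, Green's formula gives $\int\langle D(\chi\psi),dU\rangle=\varpi(\psi,dU)$, which is $4\pi$ for $\psi=1$. We set $b=\frac1{4\pi}\int\langle G,dU\rangle$, so the last assertion follows from \eqref{pairings}. After subtracting $D(\chi b)$, we have $\int\langle G,dU\rangle=0$.

\emph{Step 1: A scalar estimate.} Let $X$ be a twisted 1-form and $F$ a twisted function, both supported in $\BB_7$. We claim that the decaying $W^{1,2}_{loc}$ solution of $\Delta u=d^*X+F$ satisfies
\begin{equation}\label{scalar}
\sup_{\BB_9}\big([u]+\rho[du]\big)\le CL^2\sup\big(\rho[X]+\rho^2[F]\big).
\end{equation}
Normalise the supremum on the right to be $1$, and split $X,F$ into pieces supported in balls $\BB(x_i,c_0\rho_i)$ of bounded overlap, where $\rho_i=\rho(x_i)$. The energy estimate and Sobolev's inequality give $\|u_i\|_{L^6}\lesssim\rho_i^{1/2}$ for the corresponding solutions. Since $|u_i|$ is subharmonic outside its ball, $[u_i](x)\lesssim\rho_i/(|x-x_i|+\rho_i)$. By Lemma \ref{geometry}(1), the sum is at most
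$$C\int_{\BB_8}\frac{dx'}{(|z'|+\e^2)^2(|x-x'|+\e^2)}\le CL^2.$$
Caccioppoli's inequality gives the bound on $du$.

\emph{Step 2: The function component.} Solve $\Delta h=d^*G$. Then $[h]+\rho[dh]\le\Lambda$, and $\Omega=*(G-dh)$ is closed. On a ball of radius $c_0\rho$ we can solve $d\omega'=\Omega$, $d^*\omega'=0$ with root mean square at most $\Lambda$. Apply Lemma \ref{edge} to $(h,\omega')$. The singular term has no function component, so interior Schauder estimates give $|h|_1\le\Lambda\delta^{1/2}$.

\emph{Step 3: A primitive of $\Omega$.} We have $\int dU\wedge\Omega=0$, so the flux of $\Omega$ through each surface $\{s=\mathrm{const}\}$ vanishes. By Step 2 and Lemma \ref{geometry}(3), the pullback of $\Omega$ has $\tilde g$-norm at most $\Lambda/\rho$. In polar coordinates $(\theta_1,\theta_2)$ about the $n_1$-axis, with $m=\sin\theta_1$, we have $\tilde g\simeq\tau(ds^2+d\theta_1^2)+\sigma^2m^2d\theta_2^2$. Therefore
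$$|\Omega(\partial_s,\partial_{\theta_1})|\le\Lambda\sqrt\tau/\sigma,\qquad|\Omega(\partial_s,\partial_{\theta_2})|+|\Omega(\partial_{\theta_1},\partial_{\theta_2})|\le\Lambda m.$$
As $\sigma$ and $\tau$ increase with $|s|$, the form $\int_0^s\iota_{\partial_s}\Omega\,ds$ has $\tilde g$-norm at most $\Lambda$.

The restriction $\Omega|_{s=0}$ is exact and bounded by $\Lambda$ on the round sphere, so its Hodge primitive is log-Lipschitz. Subtracting the differential of a quadratic polynomial gives a primitive $\alpha_0$ vanishing at both poles. Its round norm is at most $\Lambda(m+\e)$, so its $\tilde g$-norm is at most $\Lambda\sqrt\tau/\sigma=\Lambda\tau/\rho$. The odd part $\alpha$ of $\alpha_0+\int_0^s\iota_{\partial_s}\Omega\,ds$ then satisfies $d\alpha=\Omega$ and $|\alpha|\le\Lambda\delta^{-1/2}\tau/\rho$. Hence $[\alpha]\le\Lambda\tau/\rho$.

Outside $\BB_3$, the function $h$ is harmonic with zero flux, so its homogeneous terms $h_k$ have $k\le-2$. There $\sum x\times\nabla h_k/(k+1)$ is a co-closed primitive of $\Omega$ of size $\Lambda|x|^{-2}$. On a spherical shell it differs from $\alpha$ by an exact form, so we can arrange that the two agree outside $\BB_6$.

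\emph{Step 4: The tips.} Solve $\Delta\varphi=G_0-d^*\alpha$. By \eqref{scalar}, $[\varphi]\le\Lambda$. Let $c_\pm U$ be the projection of $\varphi$ onto $\R U$ in $L^2(\BB(\pm e_1,\e^2))$. We claim that
\begin{equation}\label{tip}
[\varphi-c_\pm U]\le\Lambda\tau\quad\text{on }\BB(\pm e_1,1).
\end{equation}
Fix a tip, and let $\|u\|_t$ be the supremum of $[u]$ on the ball of radius $t$ about it. There is a constant $C_0$ such that, for every small $\vartheta$ and some $t_\vartheta$, twisted harmonic functions on this ball satisfy
\begin{equation}\label{decay}
\inf_c\|u-cU\|_{\vartheta t}\le C_0\vartheta\|u\|_t\qquad(t_\vartheta\e^2\le t\le1).
\end{equation}
To see this, take a sequence with $t/\e^2\to\infty$ and $\|u\|_t=1$, and rescale the ball to $\BB_1$. The disc $\{s=0\}$ shrinks to a segment. Off that segment, a subsequence of the $u$ converges to a bounded harmonic function $u_\infty$, which extends across it. Also $\hat U=U/\log(\sqrt t/\e)$ is bounded and converges to $1$ off the segment. The subharmonic functions $|u-u_\infty(0)\hat U|$ thus converge in $L^1_{loc}$ to $|u_\infty-u_\infty(0)|$. By the mean value inequality they are eventually $O(\vartheta)$ on $\BB_{2\vartheta}$, proving \eqref{decay}.

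On the ball of radius $t\geq\e^2$ we have $\tau\lesssim t$. So by \eqref{scalar}, $\varphi$ differs there from a harmonic function by at most $\Lambda t$. Given $\nu>0$, choose $\vartheta$ with $C_0\vartheta\le\vartheta^{1-\nu}$ and iterate \eqref{decay}. This gives constants $c_t$ with
$$\|\varphi-c_tU\|_t\le C_\nu\Lambda t^{1-\nu}\le C_\nu\Lambda\e^{-2\nu}t\qquad(\e^2\le t\le1).$$
Since $1\lesssim\|U\|_t\lesssim L$, summing the differences $c_t-c_{t/2}$ shows that $c_t$ may be replaced by $c_\pm$, at the cost of a factor $CL$. As $\nu$ is arbitrary, \eqref{tip} follows.

\emph{Step 5: Conclusion.} Write $c_\pm=c_1\pm c_2$ and put
$$\omega=\alpha+d(\varphi-c_1U-c_2x_1U_1),\qquad a=-c_2L.$$
Then $D(h,\omega)=(G_0,G)$, and $|\omega-a\,dx_1|\le\Lambda|x|^{-2}$ at infinity. Near $\pm e_1$ we have $x_1U_1\mp U=O(L\tau)$, so \eqref{tip} and Caccioppoli's inequality give $[\omega]\le\Lambda\tau/\rho$. By \eqref{modelbounds}, Lemma \ref{edge} now produces a normal field $\gamma$ on $\Gamma$ with an extension $-v\in\V$ of norm at most $\Lambda$. The same lemma and interior Schauder estimates show that
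$$\xi=(h,\omega)+\Lie_v\Psi_0-\chi\,(0,a\,dx_1)$$
has norm at most $\Lambda$ in $\X$. All the choices can be made linearly.
\end{proof}

\subsection{Inserting a branch circle}

For an ordinary spinor $\psi$, let $\|\psi\|_\e$ be the $C^4$ norm on $[-5,5]^3$ of the components of $\psi(x_1,\e x_2,\e x_3)$. Thus $\|\psi\|_\e$ only measures $\psi$ in a thin tube around the $x_1$-axis.

\begin{prop}\label{insert}
There is a function $\Lambda$ for which the following holds. Let $0<|\eta|\le1/\Lambda$, and let $P=D_g+V$ be a smooth operator on $\R^3$ with $V$ symmetric and
$$|\partial^k(g-g_0)|+|\partial^kV|\le\eta^2(1+|x|)^{-10}\qquad(k\le5).$$
To each solution of $P\psi=0$ on $\BB_9$ with $\|\psi-\psi_0-\eta\psi_2\|_\e<\eta^2$, one can assign a twisted solution $\Psi$ on $\BB_9$, branched along a $C^1$ circle $Z$, with these properties.
\begin{enumerate}
\item $Z$ lies inside a solid ellipsoid in $\BB_2$, called the \emph{core}. On the core $|\Psi|\simeq\dist(\cdot,Z)^{1/2}$ and $|\nabla\Psi|\lesssim\dist(\cdot,Z)^{-1/2}$, with constants depending on $\e$.
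\item Outside the core $\Psi=\psi+\phi$, where $\phi$ extends to a solution on the whole exterior, and
$$\Big|\phi+\frac{x}{3|x|^3}\Big|\le\frac{\Lambda|\eta|}{|x|^2}+\frac C{|x|^3}\qquad(|x|\geq2).$$
\item For two such solutions $\psi,\psi'$, with $\varpi$ computed on $\partial\BB_3$,
$$\sup_{|x|\geq2}|x|^2|\phi-\phi'|\le\frac\Lambda{|\eta|}\|\psi-\psi'\|_{C^0},\qquad|\varpi(\Psi,\Psi')|\le\frac\Lambda{\eta^2}\|\psi-\psi'\|_{C^0}^2.$$
\item $|\varpi(\phi,\psi)+\frac{16\pi}{45}\eta|\le\Lambda\eta^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The parameters $a,b$ of $\LL$ will be realised by translating and dilating the ellipse. For $T(x)=\theta x+x_0e_1$, let $g^T,V^T,\psi^T$ have components $g\circ T$, $\theta V\circ T$ and $\theta^{-1}\psi\circ T$. It suffices to solve the problem for these data. Parametrise $T$ by $b=(1-\theta^{-2})/3$ and $x_0=\eta\theta^2a/L$. For $|a|\le\Lambda$ and $|b|\le1/10$, the formulas for $\psi_0$ and $\psi_2$ give
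\begin{equation}\label{incoming}
\psi^T-\psi_0=\eta\theta\big(\psi_2+(b,a\,dx_1)\big)+O(\Lambda\eta^2)\qquad\text{on }\{|s|\le3\e\}.
\end{equation}
Since $\rho\lesssim\e$ there, this holds with three derivatives at scale $\rho$. It also holds after differentiating in $a$ or $b$.

For small $v\in\V$, let $\Phi_v=\mathrm{id}+v+v'$. Here $v'$ vanishes on $\Gamma$, and is the Whitney extension of a normal derivative chosen to make $\Phi_v^*g^T$ conformal to $g_0$ along $\Gamma$. The implicit function theorem, applied at each point of $\Gamma$, provides this derivative as a smooth function of size $O(|g^T-g_0|+|\nabla v|^2)$.

Given $u=(\xi,v,a,b)$ with $\xi=(h,\omega)$, put $\Phi=\Phi_{\eta\theta v}$, $\hat g=\Phi^*g^T$ and $J=(\det\hat g)^{1/6}$. We look for a solution of the form
$$\Phi^*\Psi^T=\Psi_0+\chi(\psi^T-\psi_0)+\eta\theta\,(h/J,\ \omega).$$
For $s\geq2\e$ this is $\psi^T+\phi^T$, where $\phi^T=\phi_0+\eta\theta(h/J,\omega)$. There the equation reads $(D_{g^T}+V^T)\phi^T=0$, and we impose it on the whole exterior.

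After applying $*_{\hat g}$, the principal part of the pulled-back equation is
$$(h,\omega)\mapsto(-d*_{\hat g}\omega,\ d\omega+*_{\hat g}dh).$$
For $\|u\|\le\Lambda$, the tensor $\hat g-g_0$ is $O(\Lambda|\eta|)$ with gradient $O(\Lambda|\eta|\delta^{-3/4}/\rho)$. On 1-forms, conformality along $\Gamma$ gives $*_{\hat g}=J*+O(\Lambda|\eta|\delta^{1/4})$. Consequently
\begin{align*}
|d*_{\hat g}\omega-d*\omega|_0&\le\Lambda|\eta|\,\|\xi\|_\X\,\delta^{-1/4}\tau/\rho^2,\\
|*_{\hat g}d(h/J)-*dh|_0&\le\Lambda|\eta|\,\|\xi\|_\X\,\delta^{-1/4}/\rho,
\end{align*}
where the term $(J-1)\,d*\omega$ is controlled by $\|D\xi\|_\Y$. These are the weights of $\Y$.

The forms $\Psi_0$ and $\phi_0$ are closed, so in the principal part they only enter the first component. By the same computation and \eqref{modelbounds}, they contribute $-\eta\theta D\Lie_v\Psi_0$ and a remainder of norm at most $\Lambda\eta^2$. The terms containing $V$ are at most $\Lambda\eta^2\tau/\rho$, which is within both weights. The term containing $\chi$ is handled by \eqref{incoming}, and the decay of the coefficients gives the bounds at infinity. Dividing by $\eta\theta$, the equation becomes
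$$\LL u=-D(\chi\psi_2)+\mathcal N(u,\psi).$$
Each remainder is at least quadratic in $\eta u$ and $\eta\psi_2$, or carries a factor $\eta^2$ from the hypotheses. So on the ball of radius $1/10$ about $u_1=(\xi_1,v_1,a_1,0)=-\LL^{-1}D(\chi\psi_2)$, we have
$$\|\mathcal N\|+\|\partial_u\mathcal N\|\le\Lambda|\eta|,\qquad\|\partial_\psi\mathcal N\|\le\Lambda/|\eta|.$$
The contraction principle gives a solution $u=u_1+\LL^{-1}\mathcal N(u,\psi)$, with $\|u-u_1\|\le\Lambda|\eta|$. It is a $C^1$ function of $\psi$ with derivative at most $\Lambda/|\eta|$. In particular $|\theta-1|+|x_0|\le\Lambda|\eta|$. Taking the core to be $T\{|s|\le3\e\}$, we obtain (1) and (2). The first part of (3) follows because $\|\psi-\psi'\|_\e\le C\|\psi-\psi'\|_{C^0}$ by interior estimates.

Let $\Psi_t$ correspond to the segment from $\psi$ to $\psi'$. Then $\dot\Psi_t$ is a solution of size $O(\dist^{-1/2})$ near the branch circle, so $\varpi(\Psi_t,\dot\Psi_t)=0$. Hence $\varpi(\Psi,\Psi')=\int_0^1\varpi(\Psi-\Psi_t,\dot\Psi_t)\,dt$, which gives the second part of (3).

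For (4), undoing $T$ multiplies $\varpi$ by $\theta^4=1+O(\Lambda|\eta|)$, so we may work with the transformed data on $\Sigma=\{s=3\e\}$. There $\int_\Sigma\rho^{-1}\le C$ and $|\psi_0|+|\phi_0|\le\Lambda/\rho$. The term $\varpi(\phi_0,\psi_0)$ vanishes for any metric, as both forms are exact. Moreover $\psi_0=df_0$ with $f_0=O(L)$ on $\Sigma$, so for $\xi=(h,\omega)\in\X$,
$$\Big|\int_\Sigma\omega\wedge\psi_0\Big|=\Big|\int_\Sigma f_0\,d\omega\Big|\le\Lambda\|\xi\|_\X.$$
The other terms of \eqref{flux} are bounded directly by the weights. With $\psi_1=\psi_2+a_1dx_1$, we find
$$\varpi(\phi,\psi)=\eta\,\varpi(\phi_0,\psi_1)+\eta\,\varpi(\xi_1,\psi_0)+O(\Lambda\eta^2),$$
where the right-hand side uses $g_0$. The spinor $\xi_1-\Lie_{v_1}\Psi_0+\chi\psi_1$ solves the Euclidean equation and is $O(\dist^{-1/2})$ near $\Gamma$, so $\varpi(\psi_0+\phi_0,\psi_1+\xi_1)=0$. The two polynomial solutions pair to zero, as do the two decaying ones. Hence $\varpi(\xi_1,\psi_0)=\varpi(\phi_0,\psi_1)=\varpi(\phi_0,\psi_2)$, and (4) follows from \eqref{pairings}.
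\end{proof}

\section{Cancelling the obstruction}\label{sec:ind}

In this section we construct $\mathcal U$ and $\beta$. For each $\p\in K$, we then use Proposition \ref{insert} to find twisted spinors which solve the Dirac equation for $\p+\beta$ up to an error tending to zero.

\subsection{A harmonic spinor vanishing along a circle}

Embed the solid torus $\TT=\R/\Z\times\{|z|\le1\}$ in $Y$, and extend its flat metric to a metric $g_*$. The harmonic 1-form $\psi_*=x_2\qj-x_3\qk$ extends to a spinor with no zeros outside $\TT$, since the spinor bundle has rank $4$. By Lemma \ref{perturb}, there is $\p_*=(g_*,B_*)$ with $D_{\p_*}=D$ on $\TT$ and $\ker D_{\p_*}=\R\psi_*$. Spinor bundles for nearby metrics are identified in the usual way.

Choose a spinor $\zeta$ supported outside $\TT$ with $\langle\psi_*,\zeta\rangle_{L^2}=1$, and $\beta_*$ with the same support and $c(\beta_*)\psi_*=\zeta$. For $\p$ close to $\p_*$ in $C^{32}$, the system
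\begin{equation}\label{system}
D_\p\psi=\lambda\zeta+F,\qquad\langle\psi,\zeta\rangle_{L^2}=1
\end{equation}
has a unique solution $(\psi,\lambda)$ for each $F$, with uniform Schauder estimates. We call $\lambda$ the \emph{obstruction}. Let $\G$ be the linear part of $F\mapsto\psi$. By the standard parametrix construction, its kernel is $O(\dist^{-2})$, and differs from the fundamental solution of the frozen operator by $O(\dist^{-3/2})$. These bounds are uniform in $\p$.

If $\psi$ is $C^2$-close to $\psi_*$, its $\qj$ and $\qk$ components vanish along a graph over $\R/\Z$, the \emph{axis} of $\psi$. The value of $\psi$ along its axis is the \emph{residual}
$$t_\psi(x_1)\in\C=\R\oplus\R\qi.$$
The derivative of $\psi\mapsto t_\psi$ sends $\dot\psi$ to the restriction of $\Pi\dot\psi$ to the axis, where $\Pi:\HH\to\C$ is the projection along the plane spanned by $\partial_2\psi,\partial_3\psi$.

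\subsection{The perturbation}

Let $(M_j)_{j\geq j_0}$ be integers tending to infinity, with $M_{j_0}=1000$ and $M_{j+1}-M_j\in\{0,1\}$. Define
$$r_j=1/j!,\qquad\ell_j=r_j^3,\qquad\eta_j=r_j^{1/100},\qquad R_j=r_j^{-1/10},$$
$$Q_{j_0}=r_{j_0}^{999},\qquad Q_{j+1}=(j+1)^{1-M_j}Q_j,\qquad A_j=Q_jr_j^2/\ell_j^2.$$
Then $r_j^{M_j-1}\le Q_j\le r_j^{999}$, and $Q_j=O(r_j^k)$ for every $k$. Define $\e_j$ by $U_2(\infty)=\ell_j/A_j$, and let $L_j$ be the corresponding value of $L$. A circle of generation $j$ will have length about $\ell_j$ and lie at distance about $r_j$ from the plane $x_1=0$. Its field $\phi$ will have size $A_j$ at distance $\ell_j$, and size $Q_j$ at distance $r_j$.

We adopt the following convention. At stage $j$, constants may depend on $M_j$ and on an upper bound for $\sup_{\p\in K}\|\p-\p_*\|_{C^{M_j+10}}$, and \emph{$j$ is assumed to be sufficiently large in terms of these two numbers}. To achieve this, take $\mathcal U$ inside a small $C^{1010}$ ball about $\p_*$ and choose $j_0$ large, independently of $K$. Then let $M_j$ increase slowly enough, depending on $K$. Since $\e_j\geq r_j^{M_j}$, we may assume in particular that $\Lambda(\e_j)\le r_j^{-1/1000}$. We often omit the index $j$.

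Take an $\eta^3$-net, with $O(\eta^{-18})$ elements, in the set of quadratic polynomials $\R\to\R\qj\oplus\R\qk$ with coefficients at most $10$. Starting from each of the $M$ points $(1+m/M)r$, $0\le m<M$, place a \emph{cluster} of points $y$ at spacing $r^2$, with two points for each polynomial of the net. These are the \emph{sites} of generation $j$. Each cluster has length less than $r^{3/2}$.

Let $\varphi_y$ agree on $[-20,20]$ with the polynomial attached to $y$, be supported in $[-40,40]$, and have its first twenty moments equal to zero. We choose this extension to be a fixed linear function of the polynomial. With a cutoff $\kappa(z)$ supported inside $\TT$ and equal to $1$ for $|z|\le1/2$, put
$$\beta_j=A_jL_j\ell_j^{-2}\,\kappa(z)\sum_y\varphi_y''\Big(\frac{x_1-y}{\ell_j}\Big)dx_2,\qquad\beta=s_*\beta_*+\sum_{j\geq j_0}\beta_j.$$
The sum converges in $C^\infty$, and it is as small as we wish in $C^{32}$ if $j_0$ is large. For the parameter $\p_*+s_*\beta_*$ and $F=0$, the solution of \eqref{system} is $(\psi_*,s_*)$. So by the intermediate value theorem, there is a small $s_*$ for which the obstruction of $\p_*+\beta$ with $F=0$ vanishes. This completes the definition of $\beta$.

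Fix $\p\in K$. The sites of generation $j$ can be used when the background residual $t$ satisfies
\begin{equation}\label{flat}
r_j^k|t^{(k)}(x_1)|\le Q_j/\sqrt j\qquad(|x_1|\le3r_j,\ k<M_j).
\end{equation}

\begin{lemma}\label{wkb}
Let $\psi$ be $C^{30}$-close to $\psi_*$. There is a spinor $\psi_j^\sharp$, supported in the slabs $|x_1-y|\le40\ell$ of generation $j$, with
$$\|D_\p\psi_j^\sharp+c(\beta_j)(\psi+\psi_j^\sharp)\|_{C^{10}}\le A\ell^5.$$
If $t_\psi$ satisfies \eqref{flat}, then at each site
\begin{equation}\label{profile}
t_{\psi+\psi_j^\sharp}(y+\ell u)=AL\big(\Theta\varphi_y(u)+O(r)\big)\qquad\text{in }C^{10}(|u|\le10R).
\end{equation}
Here $\Theta:\R\qj\oplus\R\qk\to\C$ is a linear map, independent of the site and close to left multiplication by $-2\qj$.
\end{lemma}

\begin{proof}
Let $\gamma$ denote Clifford multiplication by $dx_1$, and treat $u=(x_1-y)/\ell$ as an independent variable. In each slab put $\psi_j^\sharp=AL\sum_{k=-1}^{17}\ell^kw_k(x,u)$, where
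$$w_{-1}=-\gamma^{-1}c(\kappa\varphi_y'(u)dx_2)\psi,\qquad\gamma\,\partial_uw_{k+1}=-D_\p w_k.$$
The moment conditions allow every $w_k$ to be supported in $|u|\le40$. The error is $AL\ell^{17}D_\p w_{17}+c(\beta_j)\psi_j^\sharp$, which has the stated size.

On the axis $\psi=O(Q)=O(Ar^4)$, so both $t_\psi$ and the term $w_{-1}$ are negligible in \eqref{profile}. What remains is $\Pi w_0$, with the derivative falling on $\psi$. This is a linear function of $\varphi_y(u)$, whose coefficients vary by $O(r)$ over $|x_1|\le3r$. For the flat metric and $\psi=\psi_*$ it equals $(\qj\qj\qj-\qk\qj\qk)\varphi_y=-2\qj\varphi_y$.
\end{proof}

Let $o$ be the point of the axis of $\psi$ with $x_1=0$. Let $N\subset\HH$ be the plane orthogonal to $\partial_2\psi(o)$ and $\partial_3\psi(o)$, and put $\mu=|\nabla\psi(o)|/\sqrt2$. These are close to $\C$ and to $1$.

\begin{lemma}\label{normal}
In the situation of Lemma \ref{wkb}, suppose $\psi'$ is $C^{30}$-close to $\psi_*$. Suppose that near the sites of generation $j$ it solves $D_{\p+\beta}\psi'=0$ and equals $\psi+\psi_j^\sharp+O(A\ell^5)$ in $C^{10}$. Let $e\in N$ be a unit vector and let $\eta\le|\eta'|\le3\eta$.

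Then each cluster contains two sites at which there are coordinates and a gauge with the following properties. The spinor $dx_1$ is $e+O(r)$. After dilating by $1/\ell$, dividing $\psi'$ by $\mu A$, and cutting off the coefficients outside $\BB_{3R}$, the hypotheses of Proposition \ref{insert} hold for $\e_j$ and $\eta'$, with $\|\psi'-\psi_0-\eta'\psi_2\|_\e\le\eta^2/2$.
\end{lemma}

\begin{proof}
At any site, take Fermi coordinates along the axis of $\psi'$. By \eqref{profile}, $\psi'$ and its tangential derivative are $O(AL/\ell)$ there. The Dirac equation then forces the normal derivative to agree, up to $O(AL/\ell)$, with that of $\psi_*q(x_1)$. Here $q$ is $\HH$-valued, has bounded derivatives, and $|q|=\mu+O(r)$. Change the gauge to make $q$ positive. The form $\psi_*e^{\qi\vartheta}$ is again $\psi_*$ in a rotated normal frame, so we can also arrange that $dx_1=e+O(r)$.

Next, multiply the normal coordinates by $(q/\mu)^{1/2}$. Then shift them by a function of $x_1$ of size $O(AL)$, so that $\psi'$ has no $dx_2,dx_3$ components on $z=0$. Now
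$$\psi'=\psi'|_{z=0}+\mu(x_2dx_2-x_3dx_3)+O(AL\ell^{-1}|z|+|z|^2).$$
After rescaling, the second term is the transverse part of $\psi_0$ up to $O(L\e)$ in $\|\cdot\|_\e$, by the definition of $\e_j$. The remainder is $O(L\e+\ell)$. By \eqref{profile}, the first term becomes $L\mu^{-1}\mathrm{pr}_N\Theta\varphi_y+O(Lr)$.

There is a quadratic polynomial, with coefficients less than $10$ and independent of the site, whose image under $L\mu^{-1}\mathrm{pr}_N\Theta$ is $(\eta'(x_1^2-\frac13),\ Lx_1dx_1)+O(Lr)$ in these coordinates. This is the value of $\psi_0+\eta'\psi_2$ on $z=0$. Choose the sites of a nearest element of the net. The total error is then $O(L\eta^3)$. Finally, the rescaled coefficients differ from the Euclidean ones by $O(\ell R)$ in $C^5(\BB_{4R})$, and $\ell R^{11}\ll\eta^2$.
\end{proof}

Once such a site $y$ has been chosen, we keep its coordinates and gauge fixed. Let $\BB_y\subset Y$ correspond to $\BB_9$. Proposition \ref{insert} assigns a field $\phi_y(\psi'')$ to every solution $\psi''$ on $\BB_y$ within $C^0$ distance $2Ar^{1/6}\ll A\eta^2$ of $\psi'$. Let $\kappa_y$ be a cutoff falling from $1$ to $0$ between distances $R\ell$ and $2R\ell$ from the centre, and define
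$$F_y(\psi'')=-d\kappa_y\cdot\phi_y(\psi'').$$
Proposition \ref{insert}(2,3) and the bounds on $\G$ give
\begin{equation}\label{green}
|\G F_y|\le\frac{CA\ell^2}{(R\ell+\dist(\cdot,\BB_y))^2},\qquad\|\G(F_y(\psi'')-F_y(\psi'''))\|_{C^0(Y)}\le\frac{r^{1/6}}{2M}\|\psi''-\psi'''\|_{C^0(\BB_y)}.
\end{equation}
The second estimate uses $\Lambda\eta^{-1}R^{-2}\le r^{0.18}$. By interior estimates, $F_y$ is also $O(r)$ in $C^{32}$.

\subsection{The induction}

We will choose $2M_i$ sites in each generation $i$. Given the choices for $i<j$, we look for a solution of
\begin{equation}\label{stage}
D_{\p+\beta}\psi_j=\lambda_j\zeta+\sum_yF_y(\psi_j),\qquad\langle\psi_j,\zeta\rangle_{L^2}=1,
\end{equation}
where the sum is over the chosen sites. Then $\Psi_j=\psi_j+\sum\kappa_y\phi_y(\psi_j)$ extends over the cores as a twisted spinor, and
\begin{equation}\label{almost}
D_{\p+\beta}\Psi_j=\lambda_j\zeta.
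\end{equation}
Let $\psi_j^\flat$ solve \eqref{system} with the same source $F=\sum F_y(\psi_j)$, but with the terms $\beta_i$, $i\geq j$, omitted from the parameter $\p+\beta$. Write $t_j$ for its residual. Both $\psi_j$ and $\psi_j^\flat$ are $C^{30}$-close to $\psi_*$.

\begin{prop}\label{induction}
Suppose $\mathcal U$ is a sufficiently small $C^{1010}$ ball about $\p_*$, independent of $K$. Then for each $\p\in K$, the sites and the solutions of \eqref{stage} can be chosen so that for all $j\geq j_0$, the residual $t_j$ satisfies \eqref{flat} and
$$|\lambda_j|\le\eta_jA_j^2\ell_j^2,\qquad\|\psi_{j+1}-\psi_j\|_{C^0}\le A_jr_j^{1/6}.$$
\end{prop}

\begin{proof}
For $j=j_0$ there are no chosen sites. At $\p=\p_*$ we have $t_{j_0}=0$ and $\lambda_{j_0}=0$, by the choice of $s_*$. Both are Lipschitz functions of $\p$, with constants independent of $K$, so the required bounds hold if $\mathcal U$ is small. Now suppose that stage $j$ has been reached.

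\emph{Step 1: Inserting the circles.} Apply Lemma \ref{wkb} to $\psi_j^\flat$ for each generation $i\geq j$. The slabs are disjoint, so Schauder estimates for \eqref{system} give
$$\psi_j=\psi_j^\flat+\sum_{i\geq j}\psi_i^\sharp+O(A\ell^5)\qquad\text{in }C^{10}(Y).$$
Thus Lemma \ref{normal} applies with $\psi=\psi_j^\flat$ and $\psi'=\psi_j$. In each cluster choose two sites $y$, with unit vectors $e_y\in N$ and numbers $\eta\le|\eta_y|\le3\eta$ to be specified below. The next solution is $\psi_{j+1}=\psi_j+w_{new}+w_{old}$, where
$$w_{new}=\G\sum_{\text{new }y}F_y(\psi_{j+1}),\qquad w_{old}=\G\sum_{\text{old }y}\big(F_y(\psi_{j+1})-F_y(\psi_j)\big).$$
Consider continuous spinors which solve the Dirac equation on every $\BB_y$ and lie within $Ar^{1/6}$ of $\psi_j$. All the $F_y$ are defined on this complete metric space, because the earlier increments are summable. By \eqref{green}, the equation above is a contraction on it, with constant $\sum r_i^{1/6}<1/2$ and $|w_{new}|\le CAR^{-2}\ll Ar^{1/6}$. This defines $\psi_{j+1}$.

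On a ball $\BB_y$ of generation $i<j$, \eqref{green} gives $|w_{new}|\le CQ(r/r_i)^2$. Substituting this into the second part of \eqref{green} and summing over $i$, we obtain
\begin{equation}\label{old}
\|w_{old}\|_{C^0}\le CQr^{1/6},\qquad|\psi_{j+1}-\psi_j|\le CQ\quad\text{on the old balls}.
\end{equation}

\emph{Step 2: The change in the residual.} We pass from $\psi_j^\flat$ to $\psi_{j+1}^\flat$ by adding $\beta_j$, changing the old sources and adding the new ones. On $|x_1|\le r/2$, the first operation contributes $O(A\ell^5)$ by Lemma \ref{wkb}. The second contributes $O(Qr^{1/6})$, as in \eqref{old}, since \eqref{green} is uniform in the parameter.

For the third, the integral of $F_y$ is determined by the leading term of $\phi_y$ in Proposition \ref{insert}(2), with relative error $O(\Lambda\eta+R^{-1})$. So at distances comparable to $r$, the field $\G F_y$ agrees with that leading term up to $O(Qr^{1/200})$. On the line tangent to the axis at $o$, at distance $d$ from the site and on the side of $o$, the leading term is $\mu A\ell^2e_y/(3d^2)$, to the same accuracy.

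The difference $\psi_{j+1}^\flat-\psi_j^\flat$ solves $D_\p\psi=0$ on $|x_1|\le r/2$, so these estimates extend to derivatives at scale $r$. In particular, for all $i\le j$ and $k\le M+3$,
$$|\nabla^k(\psi_{i+1}^\flat-\psi_i^\flat)|\le CQ_ir_i^{-k}\qquad(|x_1|\le r_i/4,\ |z|\le1/2).$$
Summing, we see that at scale $r_i$ the spinor $\psi_i^\flat/r_i$ is within $O(r_i)$ of a linear one in $C^{M+3}$, near the point of its axis with $x_1=0$. The implicit function theorem at that scale gives
\begin{equation}\label{high}
|t_{i+1}^{(M)}-t_i^{(M)}|\le CQ_ir_i^{-M}\qquad(|x_1|\le r_i/10,\ i\le j).
\end{equation}
It also gives, in $C^M(|x|\le1/10)$,
\begin{equation}\label{effect}
t_{j+1}(rx)-t_j(rx)=c\,Q\sum_{m=0}^{M-1}\frac{\Pi v_m}{(x-1-m/M)^2}+O(Qr^{1/200}).
\end{equation}
Here $v_m\in N$ is the sum of the two vectors $e_y$ in cluster $m$. The number $c$ is close to $1/3$, the map $\Pi:N\to\C$ is close to an isometry, and neither depends on the new choices.

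\emph{Step 3: Choosing the directions.} The Taylor coefficients of $(x-u)^{-2}$ at $0$ are $(k+1)u^{-k-2}$. By the Vandermonde determinant, there are unique $v_m$ for which the sum in \eqref{effect} cancels the first $M$ Taylor coefficients of $t_j(rx)$. By \eqref{flat} they satisfy $|v_m|\le C/\sqrt j\le2$. Each is therefore a sum of two unit vectors in the plane $N$, which we take as the $e_y$. Then
$$r^k|t_{j+1}^{(k)}(0)|\le CQr^{1/200}\qquad(k<M).$$
The numbers $Q_ir_i^{-M}$ are at least $1$ and at least double at each step $i\le j$. So \eqref{high} gives $|t_{j+1}^{(M)}|\le CQr^{-M}$ on $|x_1|\le r/10$. By Taylor's theorem, for $|x_1|\le3r_{j+1}$ and $k\le M$,
$$r_{j+1}^k|t_{j+1}^{(k)}|\le CQ_j\big(r_j^{1/200}+(j+1)^{-M}\big)\le\frac{CQ_{j+1}}{j+1}.$$
Since $M_{j+1}\le M+1$, this proves \eqref{flat} at stage $j+1$. These choices do not depend on the $\eta_y$.

\emph{Step 4: Choosing the $\eta_y$.} Apply Green's formula to $\Psi_{j+1}$ and $\Psi_j$ outside the balls corresponding to $\BB_3$, where both are single-valued. By \eqref{almost} and the normalisation,
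$$\lambda_{j+1}-\lambda_j=-\sum_y\varpi_y(\Psi_{j+1},\Psi_j),$$
where $\varpi_y$ is computed on the boundary of the ball at $y$. By Proposition \ref{insert}(3) and \eqref{old}, the old sites contribute at most
$$CQ^2\sum_{i<j}M_i\Lambda(\e_i)\eta_i^{-2}\ell_i^2\le CQ^2=CA^2\ell^2r^2.$$
At a new site the term is $\varpi_y(\phi_y(\psi_{j+1}),\psi_j)$. Replacing $\psi_j$ by $\psi_{j+1}$ changes it by $O(A^2\ell^2r^{1/6})$. Proposition \ref{insert}(4) now gives
$$\lambda_{j+1}-\lambda_j=A^2\ell^2\Big(\frac{16\pi}{45}\mu^2\sum_{\text{new }y}\eta_y+O(\eta r^{1/200})\Big).$$
Two numbers $\eta_y$ of opposite signs can have any sum in $[-2\eta,2\eta]$. Since $|\lambda_j|\le\eta A^2\ell^2$, we can make the main term equal to $-\lambda_j$. Then $|\lambda_{j+1}|\le Cr^{1/200}\eta A^2\ell^2$. Passing from $j$ to $j+1$ divides $\eta A^2\ell^2$ by at most $(j+1)^{2M}$, whereas $r=1/j!$. The bound on $\lambda_{j+1}$ follows.
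\end{proof}

\section{From branched spinors to multi-monopoles}\label{sec:end}

It remains to remove the error in \eqref{almost} and to produce multi-monopoles. We use two results of Li, Parise and Zhang \cite[Section 2 and Theorem 1]{LPZ}. First, $\Z/2$-harmonic spinors satisfy $W^{1,2}$ and H\"older estimates depending only on their $L^2$ norm and on bounds for the parameter, so $\ZZ_Y$ is closed. Second, the branch set is a smooth curve near any branch point of vanishing order $1/2$. We also use Parker's gluing theorem, together with the existence of a path with transverse spectral crossing \cite[Corollary 1.5]{Par1}.

\begin{theorem}[{\cite[Theorem 1.6]{Par2}}]\label{parker}
Let $\Psi$ be a $\Z/2$-harmonic spinor for $\p$, branched along a smooth link $Z$, with $|\Psi|\geq c\dist(\cdot,Z)^{1/2}$ for some $c>0$. Suppose it is isolated and unobstructed: the linearised equation for the pair $(Z,\Psi)$ has no solutions other than rescalings of $\Psi$. Then there are parameters converging to $\p$ which carry multi-monopoles with $L^2$ norms tending to infinity. On $Y\setminus Z$, their spin$^c$ structure is the spin structure twisted by the real line bundle of $\Psi$.
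\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\p\in K$ and take the spinors $\Psi_j$, $j>j_0$, from Proposition \ref{induction}. Near the support of $\zeta$ they are close to $\psi_*\neq0$, and bounded in every $C^k$ norm by elliptic regularity. Since $\lambda_j\to0$, Lemma \ref{perturb}(1) absorbs the right-hand side of \eqref{almost} into the connection. We obtain parameters $\p_j\to\p+\beta$ in $C^\infty$ for which $\Psi_j$ is a $\Z/2$-harmonic spinor. This already proves that $\p+\beta\in\ZZ_Y$.

As $\W_Y$ is closed, it now suffices to satisfy the hypotheses of Theorem \ref{parker} after an arbitrarily small change of each $\p_j$. The resulting spin$^c$ structure will be $\mathfrak s$, since the line bundle is trivial outside finitely many balls. By Proposition \ref{insert}(1) and \cite{LPZ}, the branch set $Z$ is a smooth link, near which $|\Psi_j|\simeq\dist(\cdot,Z)^{1/2}$.

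Any other zeros of $\Psi_j$ form a compact subset of $\{|z|<1/2\}\subset\TT$, disjoint from the cores. The operator is close to $D$ there, so it has four solutions close to the constants $1,\qi,\qj,\qk$. Add to $\Psi_j$ a small combination of these, multiplied by a cutoff which is $1$ near the extra zeros and vanishes near the cores and outside $\{|z|<1/2\}$. A generic combination removes these zeros, because the bundle has rank $4$. The error is supported where the spinor is non-zero, and Lemma \ref{perturb}(1) absorbs it. Call the new spinor $\Psi$.

Finally, $\Psi$ has an asymptotic expansion along $Z$ \cite[Section 3]{Par1}. Its leading term is $(d\operatorname{Re}\zeta^{3/2})q$ in a local normal coordinate $\zeta$, with $q$ nowhere zero. Since $\mathrm{SU}(2)$ is 2-connected, there is a gauge on $Y$ in which this term is a 1-form. On twisted spinors of finite energy, the Dirac operator is then a bounded perturbation of the operator $D_g$ of a closed Lipschitz manifold. It is therefore self-adjoint with compact resolvent. A solution of the linearised equation gives a harmonic spinor $\xi-\nabla_v\Psi$, where $\xi\in W^{1,2}$ and $v$ is the displacement of $Z$. This has finite energy, since the leading term of $\Psi$ has no function component, and it lies in $W^{1,2}$ only if $v=0$ on $Z$. By Lemma \ref{perturb}(2), a small change of the connection preserves $\Psi$ and reduces the finite energy kernel to $\R\Psi$. Then $\Psi$ is isolated and unobstructed, and Theorem \ref{parker} applies.
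\end{proof}

\end{document}
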